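\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hJ}{\hat{J}}
\newcommand{\hZ}{\hat{Z}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\id}{id}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\title{Endomorphisms that commute or share an equilibrium measure}
\author{Claude}
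\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 32H50, Secondary: 37F80, 32U40}

\begin{document}

\begin{abstract}
  We determine, in every dimension and up to iteration, the structure of
  pairs of noninvertible endomorphisms of projective space that commute or,
  more generally, have the same equilibrium measure. The proof rests on
  a description of the local symmetries of the Green function.
\end{abstract}

\maketitle

\section*{Introduction}
A holomorphic selfmap of $\P^k$ is often called integrable when it commutes
with a second selfmap and shares no iterate with it. The purpose of this
paper is to describe such pairs in all dimensions. We do so by treating the
larger class of pairs $f,g$ whose equilibrium measures $\mu_f$, $\mu_g$
coincide. All endomorphisms have degree at least two.

An endomorphism of $\P(V)$ is induced by a finite homogeneous polynomial map
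$V\to V$, called a \emph{lift}. Lifts of the same degree can be added:
$(F_0\oplus F_1)(x,y)=(F_0(x),F_1(y))$. A lift is \emph{Latt\`es} if
$\dim V\ge2$ and the map on $\P(V)$ is the quotient of an affine map of an
abelian variety by a finite group.

Let $F,G:V\to V$ be lifts. By a \emph{cover} of $(F,G)$ we mean a normal
affine cone $\hZ$ with a finite Galois map $\hZ\to V$ commuting with scalar
multiplication, together with selfmaps of $\hZ$ lying over $F$ and $G$ and
denoted by the same letters, and a compact torus $\T$ of automorphisms of
$\hZ$ containing the unit scalars, such that
\begin{equation*}
  F(t\cdot z)=t^{\deg F}\cdot F(z)
  \quad\text{and}\quad
  G(t\cdot z)=t^{\deg G}\cdot G(z)
  \quad\text{for $t\in\T$}.
\end{equation*}
The pair is \emph{toric} if, in some cover, the complex torus $\T_\C$ has a
dense orbit on which $F(t)=t^{\deg F}$ and $G(t)=\theta t^{\deg G}$ with
$\theta\in\T$. It is \emph{linked} if, in some cover,
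$G\circ F=\theta\cdot G\circ G$ with $\theta\in\T$. Examples are given in
Section~\ref{sec:examples}.

\begin{thmA}
  Two endomorphisms $f,g$ of $\P^k$ satisfy $\mu_f=\mu_g$ if and only if
  some iterates $f^a$, $g^b$ have lifts
  \begin{equation*}
    F=F_0\oplus F_1\oplus\dots\oplus F_r,\qquad
    G=G_0\oplus G_1\oplus\dots\oplus G_r,
  \end{equation*}
  relative to a linear decomposition $\C^{k+1}=V_0\oplus\dots\oplus V_r$,
  such that:
  \begin{itemize}
  \item[(i)]
    for $j\ge1$, $F_j$ and $G_j$ are Latt\`es, with the same Green function;
  \item[(ii)]
    the pair $(F_0,G_0)$ is toric or linked.
  \end{itemize}
\end{thmA}
Here we allow $r=0$, and also $V_0=0$, in which case~(ii) is void.
\begin{thmB}
  If $f$ and $g$ commute, then some iterates have commuting lifts that
  decompose as above, in such a way that:
  \begin{itemize}
  \item[(i)]
    for $j\ge1$, $F_j$ and $G_j$ are Latt\`es;
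  \item[(ii)]
    the pair $(F_0,G_0)$ is toric, or $F_0=G_0$.
  \end{itemize}
\end{thmB}

For instance, suppose $f$ is not Latt\`es and has no nonempty proper totally
invariant algebraic subset. Then every endomorphism commuting with $f$ shares
an iterate with $f$, and $\mu_f=\mu_g$ is equivalent to a relation
$g^b\circ f^a=g^{2b}$; see Remark~\ref{rmk:generic}.

For $k=1$, Theorem~B goes back to Fatou, Julia and Ritt~\cite{Ritt}, with a
dynamical proof by Eremenko~\cite{Er}, and Theorem~A is essentially due to
Levin~\cite{Levin} and Levin and Przytycki~\cite{LP}. Commuting maps in higher
dimension were studied by Veselov~\cite{Ve}, and in the polynomial case on
$\C^2$ by Dinh~\cite{Dinh}. Dinh and Sibony~\cite{DS1} proved that commuting
endomorphisms of $\P^k$ with multiplicatively independent degrees are quotients
of affine maps. The case of dependent degrees was settled for $k=2$ by
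Kaufmann~\cite{Ka} and has, to our knowledge, remained open for $k\ge3$.
Recently, Y.~Zhang determined the centralizer of a general
endomorphism~\cite{Zh1} and studied measure rigidity for regular polynomial
endomorphisms~\cite{Zh2}. Integrability in the sense of an invariant pencil or
web on $\P^2$ was classified by Dabija and Jonsson~\cite{DJ1,DJ2} and by Favre
and Pereira~\cite{FP}.

As in~\cite{Er,Levin,DS1}, we obtain continuous symmetries by rescaling at a
repelling periodic point. The main point here is to make these symmetries
global. They form a local system of Lie algebras on a Zariski open set. If its
monodromy is finite, it comes from a torus acting on a cover. If not, the map
has a Latt\`es summand.

Sections~\ref{sec:killing} and~\ref{sec:selfmaps} contain the preliminaries,
and the local system is constructed in Section~\ref{sec:invariance}.
Section~\ref{sec:examples} presents the pairs that occur in the theorems.
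We prove Theorem~A in Section~\ref{sec:proof} and deduce Theorem~B in
Section~\ref{sec:commuting}.

\section{Green functions and Killing fields}\label{sec:killing}
We first fix notation; see~\cite{DS2,BJ} for the basic theory. Put
$n=k+1\ge2$, let $\pi:\C^n\setminus\{0\}\to\P^k$ be the projection and
$e=\sum z_i\partial_{z_i}$ the Euler field. Let $f$ be an endomorphism of
$\P^k$ of degree $d$, with lift $F$. The \emph{Green function}
$u=\lim d^{-j}\log\|F^j\|$ is plurisubharmonic, continuous off the origin,
and satisfies $u(\lambda z)=u(z)+\log|\lambda|$. It is the only function such
that $u\circ F=d\cdot u$ and $u-\log\|\cdot\|$ is bounded. Pullbacks of $u$
to other spaces are also denoted by $u$.

The Green current $T$ is defined by $\pi^*T=dd^cu$, and the equilibrium
measure is $\mu=\mu_f=T^k$. Let $J$ be its support. The measure
$\hat\mu=(dd^c\max\{u,0\})^n$ is the equilibrium measure of $F$, viewed as an
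endomorphism of $\P^n$, and its support is $\hJ=\pi^{-1}(J)\cap\{u=0\}$.
Neither measure charges pluripolar sets.

A bounded solution of the Monge--Amp\`ere equation on $\P^k$ is unique up to
a constant~\cite{Bl}, so $\mu$ determines $u$ up to a constant. Hence
$\mu_g=\mu$ if and only if $g$ has a lift $G$ with Green function $u$. We call
such a lift \emph{admissible}. Note that then $g^{-1}(J)=J$.

A \emph{Killing field} over an open set $U\subset\P^k$ is a $\C^*$-invariant
holomorphic vector field $\xi$ on $\pi^{-1}(U)$ whose real flow preserves
$u$. Equivalently, $(\xi+\bar\xi)u=0$ as a distribution. Killing fields form
a sheaf $\fg$ of real Lie algebras on $\P^k$. If $G$ is admissible and $a$ is
not critical for $g$, then $G_*:\fg_a\to\fg_{g(a)}$ is an isomorphism.

\begin{lem}\label{l:finite}
  Let $U\subset\C^n\setminus\{0\}$ be a ball meeting $\hJ$.
  \begin{itemize}
  \item[(i)]
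    A holomorphic vector field $\eta$ on $U$ with $\eta u=0$ is zero.
  \item[(ii)]
    The holomorphic vector fields $\xi$ on $U$ with $(\xi+\bar\xi)u=0$ form
    a real Lie algebra of dimension at most $2n^2$.
  \end{itemize}
\end{lem}
\begin{proof}
  Near a point where $\eta\ne0$, there are coordinates in which $u$ is
  independent of one variable, so $\hat\mu$ vanishes there. As $\hat\mu(U)>0$
  and $\hat\mu$ does not charge proper analytic sets, (i) follows.

  For~(ii), attach to $\xi$ the holomorphic field
  $\tilde\xi=(\xi(x),\overline{\xi(y)})$ on the product of $U$ with its
  conjugate. Its restriction to the diagonal is $\xi+\bar\xi$. Choose
  $\xi_1,\dots,\xi_q$, with $q$ maximal, such that
  $\Xi=\tilde\xi_1\wedge\dots\wedge\tilde\xi_q\not\equiv0$. Then
  $\Xi(x_0,\bar x_0)\ne0$ for some $x_0$. Near this point the fields
  $\tilde\xi$ span a regular foliation, whose leaves are the fibers of a
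  holomorphic submersion $I(x,\bar y)$. For $x\in U$ consider the linear
  system in $v\in\C^n$
  \begin{equation}\label{e:system}
    (v,0)\wedge\Xi(x,\bar y)=0\quad\text{for all $y\in U$}.
  \end{equation}
  For $x$ near $x_0$ it says that $d_xI(x,\bar y)v=0$ for all $y$ near $x_0$.

  Suppose~\eqref{e:system} has only the zero solution for some $x$ near $x_0$.
  Then there are $y_1,\dots,y_n$ such that $(I(\cdot,\bar y_i))_{i}$ is an
  immersion near $x$. If $\xi$ vanishes at all the $y_i$, the identity
  $\tilde\xi I=0$ shows that $\xi$ is in the kernel of the differential of
  this immersion, so $\xi=0$. This gives the bound $2n^2$.

  Otherwise, Cramer's rule yields a nonzero holomorphic solution $\eta$
  of~\eqref{e:system} on all of $U$. Outside the proper real analytic set
  $\{\Xi(x,\bar x)=0\}$, $\eta$ is a combination of the $\xi_i+\bar\xi_i$ with
  smooth coefficients, so $\eta u=0$ there. By continuity, $u$ is constant on
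  those local complex orbits of $\eta$ that are not contained in this set, and
  then on all of them. This contradicts~(i).
\end{proof}

\section{Inverse branches and Poincar\'e maps}\label{sec:selfmaps}
We use three known facts, for which we refer to~\cite{BD1,BD2}
and~\cite[\S1.4]{DS2}; for the third one see also~\cite[\S3]{DNT}.
\begin{itemize}
\item[(D1)]
  There is a proper algebraic subset $\cE\subset\P^k$ such that
  $d^{-kj}(f^j)^*\delta_a\to\mu$ for all $a\notin\cE$.
\item[(D2)]
  The repelling periodic points of $F$ that lie in $\hJ$ are dense in $\hJ$.
\item[(D3)]
  For each $\varepsilon>0$ there is a proper algebraic subset $D_\varepsilon$
  such that every $a\notin D_\varepsilon$ is the center of a ball $B_a$ with
  the following property. For large $j$, $f^j$ has at least
  $(1-\varepsilon)d^{kj}$ inverse branches on $B_a$, called \emph{small},
  whose images have diameters tending uniformly to zero as $j\to\infty$.
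\end{itemize}

Call a path in $\P^k$ \emph{good} if it avoids the critical values of all
iterates of $f$ and the average length of its $d^{kj}$ lifts under $f^j$ tends
to zero. The next lemma is a form of the length-area argument of~\cite{BD2}.
\begin{lem}\label{l:good}
  Almost every real segment in an affine chart of $\P^k$ is good.
\end{lem}
\begin{proof}
  Let $\omega$ be the Fubini--Study form and
  $h_j(a)=d^{-kj}\sum_{f^j(b)=a}\|(D_bf^j)^{-1}\|^2$. Then
  $\int h_j\,\omega^k\le Cd^{-kj}\int(f^j)^*\omega^{k-1}\wedge\omega=Cd^{-j}$.
  So $\sum h_j$ is integrable on almost every segment, and the integral of
  $h_j$ on such a segment tends to zero. Now apply the Cauchy--Schwarz
  inequality.
\end{proof}

Let $p\in\hJ$ be a repelling fixed point of $F$, with multipliers of moduli
$\exp\lambda_1,\dots,\exp\lambda_n$. Give the monomial $x^\alpha$ on $\C^n$ the
\emph{weight} $\alpha\cdot\lambda$, and the field $x^\alpha\partial_{x_i}$ the
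weight $\lambda_i-\alpha\cdot\lambda$. By the Poincar\'e--Dulac theorem there
are a polynomial automorphism $\Lambda$ of $\C^n$, whose $i$th component has
weight $\lambda_i$, and an entire \emph{Poincar\'e map} $\Phi$ such that
\begin{equation*}
  \Phi(0)=p,\qquad\det D\Phi(0)\ne0,\qquad F\circ\Phi=\Phi\circ\Lambda.
\end{equation*}
We call the source of $\Phi$ the \emph{Poincar\'e domain}.

The polynomials of weight $a$ form a space of finite dimension, on which the
eigenvalues of $\Lambda^*$ have modulus $\exp a$. The same holds for vector
fields and $\Lambda_*$. Therefore any invariant space of germs at $p$ of finite
dimension becomes, on the Poincar\'e domain, a space of polynomial functions or
fields that is graded by weight. This applies to $\fg_{\pi(p)}$, whose elements
then preserve $u$ on the whole Poincar\'e domain. A sum of fields of
nonnegative weights is block triangular with linear diagonal blocks, hence
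complete.

In particular $e$, which has weight $\log d$, is complete. So the image of the
open map $\Phi$ is $\C^*$-invariant, and by~(D1) it contains
$\pi^{-1}(\P^k\setminus\cE)$.

\section{The invariant local system}\label{sec:invariance}
The stalks of $\fg$ may have infinite dimension outside $J$. Nevertheless, the
stalks on $J$ spread out to a local system.

\begin{prop}\label{p:local}
  There are a hypersurface $D\supset\cE$ and a local system $\cL\subset\fg$ on
  $\P^k\setminus D$ such that $\cL_a=\fg_a$ for all $a\in J\setminus D$.
  Its monodromy group $M$ is virtually solvable.
\end{prop}
\begin{proof}
  By Lemma~\ref{l:finite}, $m=\max_{a\in J}\dim\fg_a$ is finite. Choose balls
  $B'\Subset B$ centered at a point of $J$, with $\dim\fg(B)=m$. Put
  $\delta=\mu(B')$ and $\varepsilon=\delta/4$, and let $D$ be a hypersurface
  containing $\cE\cup D_\varepsilon$. If $b\in B$ is not critical for $f^j$,
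  write $\phi_b:\fg(B)\to\fg_{f^j(b)}$ for the injection given by $F^j_*$.

  Fix $a_0\in J\setminus D$ and put $B_0=B_{a_0}$. As $\dim\fg(B_0)\le m$, every
  inverse branch $B_0\to B$ of an iterate of $f$ identifies $\fg(B)$ with
  $\fg(B_0)$. Almost every $y\in\P^k$ is the end of a good segment starting in
  $B_0$. With at most $(\varepsilon+o(1))d^{kj}$ exceptions, the lifts of this
  segment under $f^j$ have length $o(1)$ and start in the image of a small
  branch. If such a lift ends at $b\in B'$ and $j$ is large, then the lift and
  the image of the branch lie in $B$. Thus the image of $\phi_b$ is the analytic
  continuation of $\fg(B_0)$ along the segment. This continuation exists
  by~(D1), and we call it $\cL_y$. In short, $\phi_b$ has image $\cL_y$ for all
  but $(\varepsilon+o(1))d^{kj}$ of the points $b\in f^{-j}(y)\cap B'$.

  Now let $a\notin D$, and let $y_1,y_2\in B_a$ be two such points. By~(D1), at
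  least $(\delta-\varepsilon-o(1))d^{kj}$ small branches on $B_a$ take values in
  $B'$. Since $\delta>3\varepsilon$, one of them is exceptional for neither $y_1$
  nor $y_2$. It gives a subspace of $\fg(B_a)$ with germs $\cL_{y_1}$ and
  $\cL_{y_2}$. This subspace is determined by $y_1$, so its germ is $\cL_y$ for
  almost every $y\in B_a$. These subspaces therefore glue to a local system
  $\cL$ of rank $m$. It agrees with $\fg$ on $J\setminus D$ by the choice of $m$.
  By analytic continuation, $\cL$ equals the constant system $\fg(B)$ on
  $B\setminus D$, and
  \begin{equation}\label{e:invariance}
    G_*\cL=\cL\quad\text{on a Zariski open set, for every admissible $G$}.
  \end{equation}

  Take a generic base point $y$ and a continuous function $\chi\ge0$ supported
  in $B'$ with $\int\chi\,d\mu=1$. The group $M$ acts freely on the set of
  isomorphisms $\fg(B)\to\cL_y$. On this set consider the measures
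  \begin{equation*}
    \nu_j=d^{-kj}\sum_{b\in f^{-j}(y)\cap B}\chi(b)\,\delta_{\phi_b},
  \end{equation*}
  whose masses tend to one. Any $\sigma\in M$ is the monodromy of a good
  polygonal loop. If a lift of this loop runs from $b$ to $b'$ inside $B$, then
  $\sigma\circ\phi_b=\phi_{b'}$. As most lifts are short,
  $\sigma_*\nu_j-\nu_j\to0$ in total variation. So $M$ is amenable as a discrete
  group, and it is virtually solvable by the Tits alternative~\cite{Tits}.
\end{proof}

Let $\overline M$ be the complex Zariski closure of $M$ and $\Gamma$ its group
of components. Let $Z^\circ\to\P^k\setminus D$ be the associated Galois cover
with group $\Gamma$, and $Z\to\P^k$ its extension to a finite map with $Z$
normal. Fix a resolution $Z'\to Z$ that is an isomorphism over $Z_{\reg}$. Put
$R_m=H^0(Z,\cO(m))$ and $\hZ=\operatorname{Spec}\bigoplus R_m$. Away from its
vertex, this cone is the pullback of $\C^n\setminus\{0\}$ to $Z$. We write
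$\hZ^\circ$ and $\hZ_{\reg}$ for the parts over $Z^\circ$ and $Z_{\reg}$.

Let $G$ be admissible. Removing a hypersurface does not change the monodromy
group, so by~\eqref{e:invariance} the map induced by $g$ on fundamental groups
descends to a conjugation that sends $M$ into $M$. This conjugation is an
automorphism of $\overline M$, since its image has the same dimension and the
same number of components. Hence $g$ and $G$ lift to finite selfmaps of $Z$ and
$\hZ$, equivariant for an automorphism of $\Gamma$. We keep the letters $g$,
$G$ for them. After iteration, they commute with $\Gamma$. In particular we
assume this for $F$.

\begin{lem}\label{l:H1}
  Let $H$ be a finite dimensional $f^*$-stable subspace of
  $\varinjlim H^1(U,\C)$, where $U$ runs over the Zariski open subsets of
  $Z_{\reg}$. The eigenvalues of $f^*$ have modulus $\sqrt d$ on $H^1(Z',\C)$,
  and modulus $d$ on $H/(H\cap H^1(Z',\C))$.
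\end{lem}
\begin{proof}
  The first claim holds since $f^*$ multiplies the positive form
  $\int i\eta\wedge\bar\eta\wedge\omega^{k-1}$ on $H^0(Z',\Omega^1)$ by $d$.
  The values of a class on meridians define a residue divisor $\sum a_SS$ on
  $Z$, compatibly with $f^*$, and $f^*$ multiplies the norm $\sum|a_S|\deg S$
  by $d$. A class without residues extends to $Z_{\reg}$. It then extends to
  $Z'$, because the exceptional divisors are linearly independent in
  $H^2(Z',\C)$.
\end{proof}

It follows that \emph{the monodromy of $\cL$ on $Z^\circ$ is unipotent}.
Indeed, its Zariski closure is connected and solvable, hence triangular, and
$f^*$ permutes the diagonal characters $\rho$. For any homomorphism
$\ell:\C^*\to\Q$, the class $\ell\circ\rho$ is then periodic under $f^*$, so it
vanishes by Lemma~\ref{l:H1}. Thus $\rho$ has finite image, and is trivial by
connectedness.

A \emph{marked point} is a repelling periodic point of $F$ in $\hZ^\circ$ lying
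over $\hJ$. By~(D2), marked points are dense in the preimage of $\hJ$. So near
any one of them, they are not contained in an analytic hypersurface. After
iteration, a marked point $p$ is fixed and has a Poincar\'e map
$\Phi:\C^n\to\hZ$. The images of the maps $\gamma\circ\Phi$,
$\gamma\in\Gamma$, cover $\hZ^\circ$.

\begin{lem}\label{l:regular}
  Let $\cL'\subset\cL$ be a local subsystem on $\P^k\setminus D$ whose stalk at
  $p$ is spanned by fields of nonnegative weight. Let $\Delta\subset Z'$ be
  open and $X$ a section of $\cL'$ on $\Delta\cap Z^\circ$. For $s\in R_m$, the
  section $Xs$ of $\cO(m)$ extends holomorphically to $\Delta$.
\end{lem}
\begin{proof}
  Near each point, $X$ is related by some $\gamma\circ\Phi$ to a complete field
  $\tilde X$ on the Poincar\'e domain whose real flow preserves $u$. The series
  $s_t=\sum t^jX^js/j!$ pulls back to the entire function
  $s\circ\gamma\circ\Phi\circ\exp(t\tilde X)$. As $\Phi$ is open, the series
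  converges locally uniformly for all $t$. For real $t$ we have
  $|s_t|\le C\exp(mu)$, so $s_t$ extends to $\Delta$. The quotients
  $(s_t-s)/t$ converge to $Xs$ locally uniformly outside an analytic set, hence
  on all of $\Delta$ by the maximum principle.
\end{proof}

Let $\ft$ be the Lie algebra of global sections of $\cL$ on $Z^\circ$. It
defines a local subsystem of $\cL$ on $\P^k\setminus D$, and every admissible
map acts on it by an automorphism.

\begin{prop}\label{p:torus}
  The algebra $\ft$ is the Lie algebra of a compact torus $\T$ of automorphisms
  of $\hZ$. It carries a polyhedral norm given, for generic $z\in\hZ$, by
  \begin{equation}\label{e:norm}
    \|X\|=\limsup_{y\in\R,\ |y|\to\infty}|u(\exp(iyX)z)|/|y|.
  \end{equation}
  After iteration, every admissible $G$ satisfies
  $G(t\cdot z)=t^{\deg G}\cdot G(z)$ for $t\in\T$.
\end{prop}
\begin{proof}
  An eigenvector of $F_*$ in $\ft\otimes\C$ is a nonzero vector field, by
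  Lemma~\ref{l:finite}(i). It is nonzero at some marked point, so its eigenvalue
  has modulus greater than one. Thus Lemma~\ref{l:regular} applies, and $\ft$
  acts by derivations of the graded ring $\bigoplus R_m$. The automorphisms of
  the cone $\hZ$ that preserve $u$ form a compact Lie group. Let $\T$ be its
  identity component. Its Lie algebra contains $\ft$, and equals $\ft$ because
  $\cL=\fg$ on $J\setminus D$.

  For any basis $(s_i)$ of $R_1$, the function $u-\log\max|s_i|$ is bounded.
  Taking a basis of eigenvectors, we see that~\eqref{e:norm} is the spectral
  radius of $X$ on $R_1$. This is a norm, since $\ft$ acts faithfully on $R_1$
  by skew-Hermitian operators. Formula~\eqref{e:norm} gives
  $\|G_*X\|=\deg G\cdot\|X\|$. Applying $F_*^{-j}$ to a bracket, we get
  $d^{-j}\|[X,X']\|=O(d^{-2j})$, so $\ft$ is abelian. The norm is then
  polyhedral, and its group of isometries is finite. Hence $G_*/\deg G$ has
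  finite order.
\end{proof}
The complex torus $\T_\C$ acts freely on a Zariski open subset of $\hZ$. From
now on, marked points are taken in this subset.

\section{Examples}\label{sec:examples}
We describe the pairs in the two theorems, and check along the way that the
conditions in Theorem~A are sufficient.

\subsection{Latt\`es pairs}\label{sec:lattes}
Commuting affine maps of an abelian variety $A$ that descend to a quotient
$A/\Gamma\simeq\P^k$ give commuting Latt\`es maps. Examples on $\P^2$ are found
among the maps preserving the web of a smooth cubic~\cite{DJ2}. Multiplication
by $2+i$ and by $2-i$ on $\C/\Z[i]$ induces commuting maps of $\P^1$, both of
degree five, with no common iterate; compare~\cite{GTZ}.

We shall recognize Latt\`es maps by the theorem of Berteloot and
Loeb~\cite{BL}: an endomorphism whose Green current is smooth and strictly
positive on a nonempty open set is Latt\`es.

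\subsection{Toric pairs}\label{sec:toric}
On $\P^1$ these are pairs of power maps or of Chebyshev maps. On $\P^2$ they
include the power maps and the polynomial maps attached to a nodal cubic
in~\cite{DJ2}. For a toric pair, both Green functions are given on the dense
orbit by $\max\log|\chi(t)|$, where $\chi$ runs over the characters that are
regular functions of degree one on $\hZ$. In particular they agree.

\subsection{Linked pairs}
The simplest case is $G=\theta F$, where $F=H(x)\oplus y^d$ and $\theta$ rotates
the variable $y$. Another is $F=\sigma\circ G$, where $\sigma$ is linear and
$G\circ\sigma=G$. For any linked pair, the Green function $u$ of $G$ is
$\T$-invariant, since
$u(t\cdot z)=d^{-j}u(t^{d^j}\cdot G^j(z))=u(z)+O(d^{-j})$. The relation
$G\circ F=\theta\cdot G\circ G$ then gives $u\circ F=d\cdot u$, so the Green
functions agree.

\subsection{Direct sums}
The Green function of a direct sum is the maximum of the Green functions of the
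summands. Together with the above, this proves the ``if'' part of Theorem~A.

Let $F_1,G_1$ be commuting lifts of the maps of degree five in
Section~\ref{sec:lattes}, and let $H$ be a lift of any rational map of degree
five. Then $H\oplus F_1$ and $H\oplus G_1$ induce commuting maps of $\P^3$ with
no common iterate. For general $H$ they are not critically finite. By
Theorem~B, all commuting pairs of equal degree without a common iterate arise,
after iteration, by adding one and the same summand to sums of Latt\`es maps.

\section{Proof of Theorem~A}\label{sec:proof}
Let $F$ and $G$ be lifts on $\C^n$, $n\ge2$, with the same Green function $u$.
We use the notation of Section~\ref{sec:invariance}. After iteration, $F$ and
$G$ commute with $\Gamma$, and $(\hZ,\T)$ is a cover of $(F,G)$. The theorem
rests on two lemmas, which are proved afterwards.

\begin{lem}\label{l:infinite}
  If $M$ is infinite, there is a linear decomposition $\C^n=V\oplus W$ such
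  that, after iteration, $F=F_1\oplus F'$ and $G=G_1\oplus G'$ with $F_1$ and
  $G_1$ Latt\`es.
\end{lem}
\begin{lem}\label{l:finitemon}
  If $M$ is finite, then the cover $(\hZ,\T)$ makes some pair of iterates of
  $F$ and $G$ toric or linked.
\end{lem}

Granting these, we show by induction on $n$ that any two lifts with the same
Green function have iterates that decompose as in Theorem~A. For $n=0$ there is
nothing to prove, and for $n=1$ the pair is toric. Let $n\ge2$. If $M$ is
finite, we use Lemma~\ref{l:finitemon} and take $r=0$. If not, we use
Lemma~\ref{l:infinite}. The Green functions of the summands are the
restrictions of $u$ to $V$ and $W$, so the inductive hypothesis applies to
$(F',G')$. This proves Theorem~A.

\begin{proof}[Proof of Lemma~\ref{l:infinite}]
  We may assume that $F$ fixes a marked point $p$, with Poincar\'e map $\Phi$.
  Let $\fh\subset\cL_p$ consist of the germs $X$ whose continuation along any
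  loop $\sigma$ in $Z^\circ$ has the form $X+c_X(\sigma)$ with
  $c_X(\sigma)\in\ft$. It defines a local subsystem of $\cL$ on
  $\P^k\setminus D$, preserved by $F$ and $G$. The monodromy on $Z^\circ$ is
  unipotent and nontrivial, so $\fh\ne\ft$.

  \textbf{Step 1}: the weights of $\fh$.
  The map $X\mapsto c_X$ embeds $\fh/\ft$ in $H^1(Z^\circ,\R)\otimes\ft$. Since
  $F_*=d$ on $\ft$, we have $f^*c_{F_*X}=d\cdot c_X$. By Lemma~\ref{l:H1},
  \begin{equation*}
    \fh=\ft\oplus\fh_1\oplus\fh_0,
  \end{equation*}
  where the summands have weights $\log d$, $\frac12\log d$ and $0$, and
  $c_X\in H^1(Z',\R)\otimes\ft$ for $X\in\fh_1$. Also $[\fh,\ft]\subset\ft$,
  because $\ft$ is abelian. Comparing weights gives $[\fh_1,\ft]=0$.

  We claim that $\fh_0=0$. Let $X\in\fh_0$. On the Poincar\'e domain, its flow is
  complete, preserves $u$ and normalizes $\ft$. It therefore preserves the
  polyhedral norm~\eqref{e:norm}, so $[X,\ft]=0$. Next, $X$ defines a single
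  valued section of the normal bundle of the $\T_\C$-orbits. This section
  vanishes at each marked point, because the return map expands the normal space
  there, while the eigenvalues of $F_*$ on $\fh_0$ have modulus one. So it
  vanishes identically. Thus near $p$, $X(z)$ is the value at $z$ of an element
  $\varphi(z)\in\ft_\C$, where $\varphi$ is holomorphic and constant along
  orbits. The integral curve of $X$ through $z$ is
  $\tau\mapsto\exp(\tau\varphi(z))z$. By completeness, $u$ is constant on it for
  all real $\tau$. Then~\eqref{e:norm} gives $\operatorname{Im}\varphi=0$. Hence
  $\varphi$ is constant and $X\in\ft\cap\fh_0=0$.

  \textbf{Step 2}: horizontal fields.
  Let $E=H^0(Z',\Omega^1)^*$, and let $w$ be the multivalued Albanese map from
  $Z'$ to $E$, normalized by $w(p)=0$. By Lemma~\ref{l:H1}, $w\circ\Phi$ is a
  polynomial of weight $\frac12\log d$. Hence $\ft$ annihilates $w$, and $Xw\in E$
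  is constant for $X\in\fh_1$. We view $c_X$ as an $\R$-linear map $E\to\ft$,
  by identifying loops with their periods. The smooth $(1,0)$-field
  \begin{equation*}
    Y_X=X-c_X(w)
  \end{equation*}
  is then single valued, and $F_*Y_X=Y_{F_*X}$. The branches of $X$ have trivial
  local monodromy on $Z'$. By Lemma~\ref{l:regular}, they are holomorphic on
  $\hZ_{\reg}$, and $Y_Xs$ is a smooth section of $\cO(1)$ on the compact
  manifold $Z'$ for each $s\in R_1$. Fixing a norm on $\fh_1$, we get
  $\bigl|Y_X\log\|z\|\bigr|\le C\|X\|$.

  For $\tau\in\C$, the real flow of $\tau Y_X$ is complete on the Poincar\'e
  domain. Indeed, it moves $w$ linearly, and differs from the flow of $\tau X$
  by an element of $\exp\ft_\C$ depending on $w$ and on the time. Let
  $h_{\tau,X}$ be its time one map. Then
  $|u\circ h_{\tau,X}-u|\le C(1+|\tau|\,\|X\|)$. Conjugating by $\Lambda^j$
  gives
  \begin{equation*}
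    |u\circ h_{\tau,X}-u|\le Cd^{-j}(1+|\tau|\,\|F^j_*X\|)\to0,
  \end{equation*}
  since $X$ has weight $\frac12\log d$. We conclude that
  \begin{equation}\label{e:horizontal}
    Y_Xu=0.
  \end{equation}

  If $Xw=0$, then $\tau\mapsto\Phi(h_{\tau,X}(x))$ is an entire curve on which
  $u$ is constant. It is bounded, hence constant, so $Y_X=0$. Then $c_X(w)$ is
  holomorphic with values in the real space $\ft$, so $X\in\ft\cap\fh_1=0$.
  We may thus identify $\fh_1\simeq\fh/\ft$ with a subspace of $E$, via
  $X\mapsto Xw$.

  Write $c_X=b_X+\overline{b_X}$, where
  $b_X(v)=\frac12(c_X(v)+ic_X(iv))$ is antilinear in $v$. The field
  \begin{equation*}
    X^*=iY_X-c_X(iw)=iX-2i\,\overline{b_X(w)}
  \end{equation*}
  is holomorphic by the second expression, and Killing by the first one
  and~\eqref{e:horizontal}. It belongs to $\fh_1$, and $X^*w=iXw$,
  $b_{X^*}=ib_X$, $Y_{X^*}=iY_X$. So $\fh_1$ is a nonzero complex subspace of
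  $E$, and $b_X$ and $Y_X$ are $\C$-linear in $X$.

  The actions of $\Gamma$ and $G$ on $\fh/\ft$ are induced by their actions on
  $E$. For $\gamma\in\Gamma$, the difference $\gamma_*Y_X-Y_{\gamma X}$ lies in
  $\ft$ and annihilates $u$, so it is zero by Lemma~\ref{l:finite}(i). Likewise
  $G_*Y_X=Y_{G_*X}$.

  \textbf{Step 3}: reflections.
  The Albanese map of a projective variety with a polarized endomorphism is
  dominant~\cite[Corollary~1.4]{MZ}. So the wedge product $\Omega$ of a basis of
  $H^0(Z',\Omega^1)$ is nonzero. As $f^*\Omega$ is a nonzero multiple of
  $\Omega$, the divisor of zeros $S_0$ of $\Omega$ on $Z$ satisfies
  $f^*S_0\le S_0$. Taking degrees gives $S_0=0$. Thus $w$ is a submersion in
  codimension one.

  Since $\pi_1(\P^k\setminus D)$ is generated by meridians, $\Gamma$ is
  generated by elements $\gamma$ that fix a prime divisor $S\subset Z$
  pointwise. Such an element acts on $E$, which is a quotient of the tangent
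  space at a general point of $S$, as a complex reflection or as the identity.
  There is no nonzero invariant vector in $E$, as $\P^k$ has no holomorphic
  $1$-forms. A reflection is nontrivial on just one irreducible summand, so the
  irreducible summands of $E$ are pairwise nonisomorphic. Fix one of them,
  $E_1$, contained in $\fh_1$, and fix an invariant Hermitian product on $E$.
  The maps $F$ and $G$ act on each summand by a scalar.

  Suppose $\gamma$ as above is nontrivial on $E$. Then $S$ is locally a level
  set of $(1-\gamma)w$, so $\T$ preserves $S$. For $t\in\T$, the commutator
  $\gamma t\gamma^{-1}t^{-1}\in\T$ fixes the cone over $S$ pointwise and acts
  trivially on its normal bundle. As $\T$ is compact, this commutator is the
  identity. So each of our generators is trivial on $E$ or on $\ft$. In both
  cases, the relation $b_{\gamma X}(\gamma v)=\gamma_*b_X(v)$ gives
  $b_{\gamma X}(\gamma v)=b_X(v)=\gamma_*b_X(v)$. By Schur's lemma, there is a
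  $\Gamma$-invariant $\kappa\in\ft_\C$ such that
  $b_X(v)=\langle X,v\rangle\kappa$ for $X\in E_1$ and $v\in E$. If $w_1$ is
  the $E_1$-component of $w$, then
  \begin{equation}\label{e:Y}
    Y_X=\bigl(X-\overline{b_X(w)}\bigr)-\langle X,w_1\rangle\kappa
    \quad\text{for $X\in E_1$},
  \end{equation}
  and the first term on the right is holomorphic.

  \textbf{Step 4}: the splitting.
  The form $\alpha=i\partial\bar\partial|w_1|^2$ is smooth on $Z'$ and
  $\Gamma$-invariant. It descends to a closed positive current on $\P^k$ without
  mass on divisors. Let $\psi$ be a logarithmically homogeneous potential of
  this current on $\C^n$. On $\hZ_{\reg}$, the function $\psi-|w_1|^2$ is locally
  pluriharmonic.

  A logarithmically homogeneous pluriharmonic function on $\hZ_{\reg}$ is
  constant, as we see by restricting it to complete curves in $Z_{\reg}$. Since
  $F$ and $G$ multiply $\alpha$ by constants, they therefore multiply
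  $\partial\psi$ by constants. For the same reason, the holomorphic function
  $\kappa\psi$ on $Z_{\reg}$ is constant. By~\eqref{e:Y}, the function $Y_X\psi$
  on $Z_{\reg}$ is locally the sum of a holomorphic function and
  $(1-\kappa\psi)\langle X,w_1\rangle$. It is pluriharmonic, hence constant, and
  so $\kappa\psi=1$.

  Consider the distributions on $\hZ_{\reg}$
  \begin{equation*}
    \cH=\C\kappa+\{Y_X: X\in E_1\}
    \quad\text{and}\quad
    \cK=\ker dw_1\cap\ker\partial\psi.
  \end{equation*}
  We have $\kappa\psi=1$, $\kappa w_1=0$ and $Y_Xw_1=X$, so they are
  complementary at every point. They are holomorphic, by~\eqref{e:Y} and the
  local form of $\psi$. They are invariant under $\Gamma$, $\C^*$, $F$ and $G$.

  Let $\Pi$ be the projection onto $\cH$ along $\cK$. It descends to $\C^n$
  outside the cone over $D$. Over a general point of this cone, the map
  $\hZ\to\C^n$ reads $(t,y)\mapsto(t^l,y)$. The holomorphic $(1,1)$-tensors
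  invariant under the inertia group are generated by $\partial_t\otimes dt$,
  $t\partial_t\otimes dy$, $\partial_y\otimes t^{l-1}dt$ and
  $\partial_y\otimes dy$, and all of these descend holomorphically. By Hartogs'
  theorem, $\Pi$ is an entire matrix valued function on $\C^n$. It is
  homogeneous of degree zero, hence constant. Let $V$ be its image and $W$ its
  kernel. The differentials of $F$ and $G$ commute with $\Pi$, so
  $F=F_1\oplus F'$ and $G=G_1\oplus G'$. Moreover $\dim V=\dim E_1+1\ge2$.

  Finally, $u(x,y)=\max\{u_1(x),u'(y)\}$, where $u_1$ is the Green function of
  $F_1$ and $G_1$. For $x$ in a Zariski open subset of $V$ we can choose $y$ so
  that $\pi(x,y)\notin D$ and $u=u_1$ near $(x,y)$. The Euler field $\Pi e$ of
  $V$ annihilates $w_1$, so it forms a frame of $V$ together with fields $Y_X$,
  $X\in E_1$. By~\eqref{e:horizontal} and homogeneity, the derivatives of $u_1$
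  in this frame are constant, so $u_1$ is smooth near $x$. The Green current on
  $\P(V)$ is thus smooth on a Zariski open set. Its top power has full mass
  there, so it is strictly positive somewhere. By~\cite{BL}, $F_1$ and $G_1$ are
  Latt\`es.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:finitemon}]
  Here every Killing germ at a marked point belongs to $\ft$. Suppose first that
  $\T_\C$ has a dense orbit. This orbit contains a fixed point of $F$, which we
  take as origin. Then $F(t)=t^d$ and $G(t)=\theta t^{\deg G}$ with
  $\theta\in\T_\C$. The function $u$ is given by the formula in
  Section~\ref{sec:toric}. Since $G$ is admissible, $u$ is invariant under
  $\theta$, and this forces $\theta\in\T$. So the pair is toric.

  Assume from now on that there is no dense orbit. A \emph{similarity} is a
  local biholomorphism $h$ such that $u\circ h=cu$ and $h_*e=ce$ for some $c>0$.
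  A holomorphic field $\xi$ generates similarities if and only if
  $(\xi+\bar\xi)u=cu$ and $[e,\xi]=ce$ for some $c\in\R$, which we call its
  \emph{rate}. In Steps~1 and~2, $q$ is a marked point, and we work on the
  Poincar\'e domain of an iterate of $F$ that fixes $q$.

  \textbf{Step 1}: a germ $\xi$ at $q$ that generates similarities lies in $\ft$.
  This is clear if the rate is zero, so suppose the rate is one. Let $q'$ be a
  marked point near $q$, of period $l$. At $q'$, the germ $F^l_*\xi-\xi$ has rate
  zero, so it equals $(d^l-1)X$ with $X\in\ft$. Then $\xi-X$ is invariant under
  $F^l$, and vanishes at $q'$. Thus $\xi$ is tangent to the $\T_\C$-orbits at all
  marked points near $q$, hence everywhere.

  Taking $q'=q$, we may assume $\Lambda_*\xi=\xi$. Then $\xi$ has weight zero, is
  complete, and vanishes at the origin. For a suitable $t>0$, the automorphism
  $h=\exp(t\xi)\circ\Lambda^{-1}$ preserves $u$. The maps $\Phi\circ h^j$,
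  $j\in\Z$, are then locally uniformly bounded, so the eigenvalues of $Dh(0)$
  have modulus one. As $h$ commutes with $\Lambda$, the origin is repelling for
  $\exp(t\xi)$, and $D\xi(0)$ is invertible. But the image of $D\xi(0)$ is tangent
  to the orbit of $q$. So this orbit is open, a contradiction.

  \textbf{Step 2}: similarities near the identity lie in $\T$.
  Choose arbitrarily small balls $B'\Subset B$ around the origin, for a suitable
  norm, with $\Lambda^{-1}(B)\subset B'$. Write $|h|_B=\sup_B|h-\id|$. Fix a real
  subspace $N\subset\C^n$ complementary to $\ft(0)$. A similarity $h$ on $B$ is
  \emph{normalized} if $h(0)\in N$. If $|h|_B$ is small, we can normalize $h$ by
  composing it with $\exp X$, where $X\in\ft$ and $\|X\|\le C|h(0)|$.

  We claim that $|h|_{B'}=o(|h|_B)$ for normalized similarities, as
  $|h|_B\to0$. Otherwise there are such maps $h_j$, with
  $\varepsilon_j=|h_j|_B\to0$, for which $(h_j-\id)/\varepsilon_j$ converges
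  locally uniformly on $B$ to a field $\xi\ne0$. For small $t>0$, the iterates
  $h_j^{\lfloor t/\varepsilon_j\rfloor}$ converge to $\exp(t\xi)$ near the
  origin. So $\xi$ generates similarities, and $\xi\in\ft$ by Step~1. But
  $\xi(0)\in N$ and $\T$ acts freely at $q$, so $\xi=0$. This proves the claim.

  Let $h_0$ be normalized with $|h_0|_B$ small, and let $h_{j+1}$ be the
  normalization of $\Lambda\circ h_j\circ\Lambda^{-1}$. Then
  $|h_{j+1}|_B\le C|h_j|_{B'}$, so by the claim $|h_j|_B$ tends to zero faster
  than any geometric sequence. Near the origin,
  \begin{equation*}
    \Lambda^{-j}\circ h_j\circ\Lambda^j=\exp(X_j)\circ h_0,
  \end{equation*}
  where $X_j\in\ft$ and $\|X_{j+1}-X_j\|\le C|h_j|_B$. So $X_j$ converges to some
  $X$. The polynomials $\Lambda^{\pm j}$ have bounded degree and coefficients of
  size $O(C^j)$. Hence every Taylor coefficient of the left hand side converges
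  to that of the identity. This gives $h_0=\exp(-X)$.

  \textbf{Step 3}: the relation.
  We may assume that $F$ fixes a marked point $p$. Let $\phi:U\to U$ be the
  contracting local inverse of $F$ at $p$. Choose integers $m_j$ with
  $1\le(\deg G)^jd^{-m_j}<d$, and put
  $\varphi_j=G^j\circ\phi^{m_j}:U\to\hZ$. The functions $u\circ\varphi_j$ are
  locally uniformly bounded. Along a subsequence, $\varphi_j$ therefore converges
  to a map $\varphi$ with $u\circ\varphi=cu$ and $\varphi_*e=ce$, where $c\ge1$.
  By Lemma~\ref{l:finite}(i), $\varphi$ has generic rank $n$. So it is a local
  biholomorphism at some marked point $q\in U$.

  The similarities $\varphi^{-1}\circ\varphi_j$ tend to the identity near $q$, so
  they eventually lie in $\T$, by Step~2. Since $\phi$ and $G$ normalize $\ft$, we
  find $j<j'$ and $\theta\in\T$ with $\varphi_j=\theta\cdot\varphi_{j'}$ near
  $q$. Composing with $F^{m_{j'}}$ gives, on an open set and hence everywhere,
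  \begin{equation*}
    G^j\circ F^m=\theta\cdot G^{j+l},
  \end{equation*}
  where $l=j'-j\ge1$ and $m=m_{j'}-m_j$. Comparing degrees shows that $m\ge1$.
  By induction, $G^j\circ F^{im}\in\T\cdot G^{j+il}$ for all $i\ge1$. Choose $i$
  with $il\ge j$ and compose with $G^{il-j}$. We obtain
  $G^{il}\circ F^{im}\in\T\cdot G^{2il}$, so $(F^{im},G^{il})$ is linked.
\end{proof}

\section{The commuting case}\label{sec:commuting}
It remains to deduce Theorem~B. If $f$ and $g$ commute, their lifts commute up
to a scalar, and after rescaling $F$ we have $F\circ G=G\circ F$. If $u$ is the
Green function of $F$, then $u\circ G/\deg G$ has the properties that
characterize $u$. So $G$ is admissible, and the induction in
Section~\ref{sec:proof} applies to $F$ and $G$. The summands it produces commute.
We only have to show that, in the linked case of Lemma~\ref{l:finitemon},
commuting maps have a common iterate.

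On $\hZ$ we have $F\circ G=\gamma\circ G\circ F$ for some $\gamma\in\Gamma$, and
both maps commute with $\Gamma$. Replacing $F$ by $F^{|\Gamma|}$ before applying
the lemma, we may assume that they commute on $\hZ$. After further iteration,
they have the same degree $d$ and
\begin{equation*}
  F\circ G=G\circ F=\theta\cdot G\circ G.
\end{equation*}
As $G$ is surjective, $F=\theta\cdot G$. Then
$G\circ F=\theta^d\cdot G\circ G$, so $\theta^{d-1}=1$. Thus $\theta$ commutes
with $G$, and $F^{d-1}=G^{d-1}$. This proves Theorem~B. The same computation
shows that a commuting toric pair of equal degrees has a common iterate.

\begin{rmk}\label{rmk:generic}
  Suppose $\mu_f=\mu_g$, where $f$ is not Latt\`es and has no nonempty proper
  totally invariant algebraic subset. The iterates of $f$ have the same
  properties. Each $\P(V_j)$ is totally invariant, so $r=0$, and we are in the
  setting of Lemma~\ref{l:finitemon}.

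  Moreover, $\T$ consists of the unit scalars. Otherwise, take $X\in\ft$ that is
  not scalar on $R_1$. The points of $Z$ where
  $\lim_{y\to+\infty}u(\exp(iyX)z)/y$ is not maximal form the base locus of an
  extreme eigenspace of $X$ in $R_1$. This is a proper algebraic subset. It
  contains the limit points of a generic orbit as $y\to-\infty$. It is totally
  invariant, and so is its image in $\P^k$, a contradiction.

  The pair is therefore linked, with $\theta$ scalar, and $g^b\circ f^a=g^{2b}$
  on $\P^k$ for some $a,b\ge1$. Conversely, this relation implies
  $\mu_f=\mu_g$, as in Section~\ref{sec:examples}. If $f$ and $g$ commute, it
  gives $f^a=g^b$.
\end{rmk}

\end{document}
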